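\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\TT}{\widetilde{\Theta}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[The Lagrange spectrum in higher rank]{On the Lagrange spectrum for matrices and for diagonal flows in higher rank}
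\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in higher rank only algebraic orbits can stop a Lagrange spectrum from being an interval. Consider any diagonal flow on an irreducible arithmetic quotient of real rank at least two, and any height function. If an orbit is not attracted to a proper homogeneous subspace, then every asymptotic height above its own is attained exactly, on every unstable horosphere. In Diophantine terms, for $m+n\ge3$ and arbitrary norms, the Lagrange constants of the $m\times n$ matrices with algebraically independent entries form an interval. Among these matrices each level set has the Hausdorff dimension of the corresponding superlevel set. If $m$ and $n$ are coprime, the entire Lagrange spectrum is an interval together with a countable set coming from number fields. The key step is that a missing value produces a compact invariant set with local product structure, and that such sets are rigid. These results give a counterpart, for ordinary approximation, of the theorems of Hussain, Schleischitz and Ward and of Agin and Weiss on the Dirichlet spectrum.
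\end{abstract}

\maketitle

{\footnotesize Math Subject Classification 2020: 11J06, 11J13, 11J83, 37A17}

\section{Ordinary approximation for systems of linear forms and arbitrary norms}\label{intro}

Fix positive integers $m,n$, put $d=m+n$, and choose norms $\|\cdot\|_1$ on $\R^n$ and $\|\cdot\|_2$ on $\R^m$. The approximation function of $\Omega\in\R^{m\times n}$ is
\[
\psi_\Omega(t)=\min\{\|\Omega\boldsymbol q+\boldsymbol p\|_2:\ \boldsymbol p\in\Z^m,\ \boldsymbol q\in\Z^n,\ 0<\|\boldsymbol q\|_1\le t\}.
\]
As in \cite{HSW} we attach to it the two numbers
\[
\Theta(\Omega)=\limsup_{t\to\infty}t^{n/m}\psi_\Omega(t),\qquad
\TT(\Omega)=\liminf_{t\to\infty}t^{n/m}\psi_\Omega(t),
\]
the \emph{Dirichlet constant} and the \emph{Lagrange constant}. Their sets of values are the \emph{Dirichlet spectrum} $\mathcal D_{m,n}$ and the \emph{Lagrange spectrum} $\mathcal L_{m,n}$. A matrix is badly approximable when $\TT(\Omega)>0$. Such matrices form a null set of Hausdorff dimension $mn$ \cite{Schmidt}.

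For $m=n=1$ both spectra are complicated. The set $\mathcal L_{1,1}$ consists of Markov's discrete sequence, a fractal part, and an interval starting at $0$ known as Hall's ray, see \cite{Hall,CF,Moreira}. For $d\ge3$ the Dirichlet spectrum is much simpler. Hussain, Schleischitz and Ward \cite{HSW} proved for many pairs $(m,n)$ that it contains an interval, and bounded the Hausdorff dimension of the level sets from below. Agin and Weiss \cite{AW} then showed that it always is an interval.

Those constructions make repeated use of extremely good rational approximations. This is impossible when $\TT$ has to stay positive, and much less is known about $\mathcal L_{m,n}$. We study it on two levels.
\begin{itemize}
\item In Section~\ref{matrices} we describe $\mathcal L_{m,n}$ for all $d\ge3$ and all norms. It is an interval once the matrices with algebraically dependent entries are removed. For coprime $m,n$ only countably many matrices need to be removed. We also compare the dimensions of level sets and superlevel sets. These statements are not restricted to small constants.
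\item In Section~\ref{flows} we state the main dynamical result, Theorem~\ref{main}. It shows that the same principle holds for every diagonal flow on an irreducible arithmetic quotient of real rank at least two. It fails in rank one.
\end{itemize}

\subsection{A note on recent work}\label{recent}
Three recent papers are close to our topic.
\begin{itemize}
\item Kleinbock \cite{K} proved that for $d\ge3$ the \emph{closure} of $\mathcal L_{m,n}$ is an interval, and obtained a similar theorem for flows whose centralizer has no bounded orbit. He moves a bounded orbit continuously by the centralizer. This takes it out of the family of lattices attached to matrices, so the method yields density but no prescribed value.
\item Cheung, Wang and Zhang \cite{CWZ} proved that $\mathcal L_{2,1}$ contains a Hall ray for every norm. For $m=n$ and maximum norms, Ward had observed that scalar matrices provide one, see \cite[\S1.2]{K}.
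\item Wei and Yang \cite{WY} obtained a Hall ray in $\mathcal L_{m,1}$ for all $m\ge2$, also with weights. They showed that for small $\lambda$ the level set at $\lambda$ has dimension at least $m-O(1/\log(1/\lambda))$.
\end{itemize}
The last two papers concern a neighbourhood of $0$. None of the three decides which values occur in the rest of the spectrum.

\section{On the Lagrange spectrum for a system of linear forms}\label{matrices}

In this section $d=m+n\ge3$ and both norms are arbitrary.

\subsection{The shape of the spectrum}
Let $\mathcal I\subset\R^{m\times n}$ be the set of matrices whose entries are algebraically independent over $\Q$.

\begin{theorem}\label{interval}
There is $\lambda^*>0$ such that $\TT(\mathcal I)$ equals $[0,\lambda^*)$ or $[0,\lambda^*]$. Each $\lambda\in[0,\lambda^*)$ is attained on a dense subset of $\mathcal I$.
\end{theorem}

For coprime $m,n$ we can say much more about the remaining matrices. Put
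\[
E_\Omega=\{(-\Omega\boldsymbol q,\boldsymbol q):\boldsymbol q\in\R^n\}\subset\R^d .
\]
Say that $\Omega$ is \emph{of number field type} if $E_\Omega$ is invariant under an element of $\SL_d(\Z)$ with irreducible characteristic polynomial. Such an element has finitely many invariant subspaces, so there are countably many such matrices. For $n=1$, their entries together with $1$ form a basis of a number field.

\begin{theorem}\label{coprime}
Suppose that $\gcd(m,n)=1$. Then the Lagrange constants of the matrices that are not of number field type form an interval. In particular $\mathcal L_{m,n}$ is the union of a nondegenerate interval starting at $0$ and an at most countable set.
\end{theorem}

\begin{remark}
So in coprime dimensions the fractal part of the classical spectrum has no counterpart. By \cite[Theorem 1.1]{K}, if the interval does not reach $\sup\mathcal L_{m,n}$, then the countable set is dense in the remaining range.
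\end{remark}

\subsection{The level sets}
We use the convention $\dim_H\emptyset=0$.

\begin{theorem}\label{dimension}
For every $\lambda>0$ we have
\[
\dim_H\{\Omega\in\mathcal I:\TT(\Omega)=\lambda\}=\dim_H\{\Omega\in\mathcal I:\TT(\Omega)\ge\lambda\}.
\]
The same holds with $\R^{m\times n}$ in place of $\mathcal I$ if $\gcd(m,n)=1$, or if $\dim_H\{\TT\ge\lambda\}>mn-1$.
\end{theorem}

\begin{remark}
The last condition holds for all small $\lambda$. Hence Simmons's first order expansion \cite[Theorem 1.3]{Simmons} for the dimension of the superlevel sets, as $\lambda\to0$, is valid for the level sets too.
\end{remark}

\begin{remark}
We do not compute $\lambda^*$, and for $\gcd(m,n)>1$ we do not describe the part of the spectrum beyond it. The proofs need a full unstable horosphere, so they do not apply to weighted approximation.
\end{remark}

\section{The Lagrange spectrum of a diagonal flow}\label{flows}

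Let $\mathbf G\subset\SL_N$ be a connected, simply connected, $\Q$-almost simple algebraic group. Let $G=\mathbf G(\R)$, with Lie algebra $\fg$, let $\Gamma$ have finite index in $G\cap\SL_N(\Z)$, and put $X=G/\Gamma$. Let $(g_t)$ be a nontrivial one-parameter subgroup of $G$ that is diagonalizable over $\R$. Write $\fg=\bigoplus\fg_\alpha$, where $\Ad(g_t)=e^{\alpha t}$ on $\fg_\alpha$. Let $U^+$, $Z$, $U^-$ be the connected subgroups with Lie algebras
\[
\fu^+=\bigoplus_{\alpha>0}\fg_\alpha,\qquad \fg_0,\qquad \fu^-=\bigoplus_{\alpha<0}\fg_\alpha .
\]
A \emph{height function} is a continuous $f:X\to\R$ whose sublevel sets $\{f\le c\}$ are compact. Put
\[
\bar f(x)=\limsup_{t\to\infty}f(g_tx).
\]
The Lagrange spectrum of the unstable horosphere $U^+x'$ is the set $\bar f(U^+x')$.

For a $\Q$-subgroup $\mathbf H$ of $\mathbf G$, let $\boldsymbol v_{\mathbf H}\in\bigwedge^{\dim\mathbf H}\fg$ be a nonzero rational vector representing its Lie algebra. We call $x=g\Gamma$ \emph{exceptional} if $\{g_tg\boldsymbol v_{\mathbf H}:t\ge0\}$ is bounded for some $\mathbf H$ with $0<\dim\mathbf H<\dim\mathbf G$. The set of exceptional points is invariant under $U^-Z$.

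\begin{theorem}\label{main}
Suppose that $G$ has real rank at least two, and let $f$ be a height function. Let $x\in X$ be non-exceptional and let $\bar f(x)<c<\sup f$. Then for every $x'\in X$ the set
\[
\{u\in U^+:\bar f(ux')=c\}
\]
is dense in $U^+$.
\end{theorem}

\begin{remark}\label{exc}
Exceptional points are very special. If $g\Gamma$ is exceptional, then $g_tg\boldsymbol v_{\mathbf H}$ converges to some $\boldsymbol v$. As $\Gamma\boldsymbol v_{\mathbf H}$ is discrete, every limit point of the forward orbit has the form $g'\Gamma$ with $g'\boldsymbol v_{\mathbf H}=\boldsymbol v$. So all limit points lie on one closed orbit of a proper algebraic subgroup.

Moreover, each $\mathbf H$ confines $g$ to a proper algebraic subset of $G$. Otherwise $g_t$ would have no positive weight on the span of $G\boldsymbol v_{\mathbf H}$, and would therefore act trivially on it. By $\Q$-simplicity $G$ would act trivially too, and the Lie algebra of $\mathbf H$ would be a proper nonzero rational ideal.
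\end{remark}

Points with bounded orbit have full Hausdorff dimension \cite{KM}, so some of them are non-exceptional. This gives the following.

\begin{corollary}
Suppose that $G$ has real rank at least two and that $X$ is not compact. For each height function $f$ there is $c_f<\infty$ such that the Lagrange spectrum of every unstable horosphere contains $(c_f,\infty)$, while values below $c_f$ are taken only at exceptional points.
\end{corollary}

\begin{remark}
The rank assumption cannot be dropped. For $\SL_2$ the exceptional points on the standard horocycle correspond to rational and quadratic numbers. All irrationals with partial quotients in $\{1,2\}$ have $1/\TT\le\sqrt{12}$, yet $1/\TT$ takes no value in $(\sqrt{12},\sqrt{13})$, see \cite{CF}.
\end{remark}

\section{Brief outline of proofs}

Start with an orbit that eventually stays below the level $c$. We try to insert a detour that climbs almost to $c$ without reaching it, and then resumes the old orbit translated by an element of $Z$. If this can always be done, infinitely many detours give an orbit with $\bar f=c$ (Section~\ref{detours}). The detours can be so sparse that no Hausdorff dimension is lost (Section~\ref{dimproof}).

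If it cannot be done, we call the orbit trapped. In Section~\ref{trapped} we pass from a trapped orbit to a compact invariant set $C$ that contains all nearby orbits leaving it and returning to it. The return maps of $C$ generate an algebraic group $\mathbf L$, and $C$ is invariant under every semisimple subgroup of $\mathbf L$ that centralizes the flow. We then show that $\mathbf L\ne\mathbf G$, which makes the original orbit algebraic. In general this uses measure rigidity (Section~\ref{mainproof}). For matrices Minkowski's theorem suffices (Section~\ref{matrixproof}).

Several ingredients are borrowed. Prescribing a limit superior by a nested construction goes back to Khintchine and is the scheme of \cite{AW}. The importance of $Z$ for the Lagrange spectrum was shown in \cite{K}, and \cite{CWZ} control the drift along $Z$ for an explicit horseshoe. The group of small elements of $Z$ preserving $C$ is a version of Brin's transitivity group \cite{Brin}, and Section~\ref{stepone} is in the spirit of the non-arithmeticity results in \cite{Benoist,Winter}. The counting in Section~\ref{steptwo} follows Bowen \cite{Bowen74}. The use of coprime multiplicities in Section~\ref{coprimeproof} follows Serre's work on Hodge--Tate modules \cite{Serre}.

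\section{Attaining a value by detours}\label{detours}

In Sections~\ref{detours} and \ref{trapped} the rank of $G$ is arbitrary. We fix a height function $f$ and a level $c$.

\subsection{Gluing orbits}
Let $\|\cdot\|$ be the Hilbert--Schmidt norm for an inner product on $\R^N$ that makes the $g_t$ symmetric. Put $|g|=\|g-I\|$ and $\cN_\varepsilon=\{g\in G:|g|<\varepsilon,\ |g^{-1}|<\varepsilon\}$. If $\kappa$ is the least positive weight $\alpha$, then
\[
|g_tvg_{-t}|\le e^{-\kappa t}|v|,\qquad |g_{-t}ug_t|\le e^{-\kappa t}|u|\qquad(v\in U^-,\ u\in U^+,\ t\ge0).
\]
The letters $v,z,u$, with or without indices, always denote elements of $U^-,Z,U^+$ respectively. For small $\varepsilon$, each $g\in\cN_\varepsilon$ is uniquely a product $g=vzu$, and the factors lie in $\cN_{O(\varepsilon)}$. We write $v=g^-$, $z=\pi(g)$, $u=g^+$. These three maps extend to regular maps on a Zariski open subset of $\mathbf G$ containing $U^-ZU^+$.

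Suppose $p'=vzu\,p$ with $vzu\in\cN_\varepsilon$, and consider the point
\[
up=z^{-1}v^{-1}p'.
\]
Its orbit is $O(\varepsilon)$-close to that of $p$ for $t\le0$, and to that of $p'$ for $t\ge0$. It is backward asymptotic to the orbit of $p$ and forward asymptotic to the orbit of $z^{-1}p'$. We call this operation \emph{gluing}.

Write $p\leadsto p'$ if there are $c_1<c$ and forward orbit segments contained in $\{f\le c_1\}$ whose initial points tend to $p$ and whose final points tend to $p'$. Segments of length zero are allowed. By gluing, and by uniform continuity of $f$ on compact sets, the relation is transitive. If $q$ is an accumulation point of the segments, then $p\leadsto q\leadsto p'$. For sets, $Y\leadsto Y'$ means that the relation holds for all pairs of points.

Let $\bar f(x)<c$, and let $Y=\omega(x)$ be the set of limit points of $g_tx$ as $t\to\infty$. Denote by $\mathcal Y(x)$ the family of compact subsets of $\{f<c\}$ that are Hausdorff limits of translates $z_jY$. Each $Y'\in\mathcal Y(x)$ is invariant under the flow. It also satisfies $Y'\leadsto Y'$, as one sees from late segments of the orbits of $z_jx$. Put
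\[
W(x)=\{p\in X:\ Y\leadsto p\leadsto Y'\text{ for some }Y'\in\mathcal Y(x)\}.
\]
We call $x$ \emph{trapped} if $\bar f(x)<c$ and $\sup_{W(x)}f<c$. We call $x$ \emph{free} if $\bar f(x)<c$ and no point of $U^-Zx$ is trapped.

\subsection{The construction}

\begin{lemma}\label{detour}
Suppose that $\sup_{t\ge t_*}f(g_tx)<c$ and that $x$ is not trapped. Let $\eta>0$. Then there is $R$ such that, for arbitrarily large integers $s$, there are $u\in U^+$ and $w\in U^-Z$ with
\[
|u|\le1,\qquad\|w\|\le R,\qquad ug_sx=wg_sx,
\]
for which the point $x'=g_{-s}ug_sx$ satisfies
\[
\sup_{t\ge t_*}f(g_tx')<c,\qquad\sup_{t\ge s-1}f(g_tx')>c-\eta .
\]
\end{lemma}

\begin{proof}
Choose $p$ with $f(p)>c-\eta$ and $Y\leadsto p\leadsto Y'$, where $Y'=\lim z_jY\in\mathcal Y(x)$. Fix $y\in Y$. Passing to a subsequence, $z_jy\to y'\in Y'$. Take $c_1<c$ larger than $\sup_{t\ge t_*}f(g_tx)$ and $\max_{Y'}f$, and so close to $c$ that the following holds: for every $\varepsilon>0$ some segment in $\{f\le c_1\}$ runs from $\cN_\varepsilon y$ through $\cN_\varepsilon p$ to $\cN_\varepsilon y'$.

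Fix a small $\varepsilon$, such a segment, of length $\tau$ say, and $z=z_j$ with $zy\in\cN_\varepsilon y'$ and $\max_{zY}f<c_1$. There are arbitrarily large real $s$ with
\[
g_sx\in\cN_\varepsilon y,\qquad zg_sx\in\cN_\varepsilon y',\qquad f(zg_tx)\le c_1\quad(t\ge s).
\]
Glue the segment to the forward orbit of $zg_sx$, and then glue the backward orbit of $g_sx$ to the result. We obtain
\[
ug_sx=z_2^{-1}v_2^{-1}\,g_{-\tau}\,z_1^{-1}v_1^{-1}\,z\,g_sx
\]
with $u,v_1,v_2,z_1,z_2\in\cN_{O(\varepsilon)}$. The element applied to $g_sx$ on the right lies in $U^-Z$ and is bounded independently of $s$. From time $t_*$ on, the orbit of $x'$ is $O(\varepsilon)$-close to $\{f\le c_1\}$, and after time $s$ it passes $O(\varepsilon)$-close to $p$. This gives both inequalities when $\varepsilon$ is small. Finally, replace $s$ by $\lceil s\rceil$ and conjugate $u$ and $w$ accordingly.
\end{proof}

\begin{proposition}\label{attain}
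Let $x$ be free and $x'\in X$. Let $\mathcal G\subset U^+$ be a $G_\delta$ set containing every $u$ with $ux'\in U^-Zx$. Then $\{u\in\mathcal G:\bar f(ux')=c\}$ is dense in $U^+$.
\end{proposition}

\begin{proof}
Write $\mathcal G=\bigcap_k\mathcal G_k$ with $\mathcal G_k$ open, and let $V_0\subset U^+$ be compact with nonempty interior. The flow is mixing by Moore's theorem, so expanding translates of open pieces of horospheres become dense \cite{KM}. Hence there are $u_0\in\operatorname{int}V_0$ and $t$ with $g_tu_0x'=vzx$, where $z$ is as close to $1$ as we like. So we can arrange that $\sup_{t\ge t_*}f(g_tu_0x')<c$ for some $t_*$.

Suppose that $u_{k-1}\in\operatorname{int}V_{k-1}$, that $u_{k-1}x'\in U^-Zx$, and that $\sup_{t\ge t_*}f(g_tu_{k-1}x')<c$. Then $u_{k-1}x'$ is not trapped. Apply Lemma~\ref{detour} to it with $\eta=1/k$. This gives a number $R_k$ and then, for a large integer $s_k$ of our choice, a point $u_kx'\in U^-Zx$ with $|u_ku_{k-1}^{-1}|\le e^{-\kappa s_k}$. We choose $s_k$ so large that $u_k\in\operatorname{int}V_{k-1}$ and
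\begin{equation}\label{sparse}
s_k>\max\{s_{k-1},\,t_*,\,R_k,\,e^k\},\qquad s_0=0.
\end{equation}
There is $t_k\ge s_k-1$ with $f(g_{t_k}u_kx')>c-1/k$. Let $V_k\subset V_{k-1}\cap\mathcal G_k$ be a compact neighbourhood of $u_k$ on which this inequality persists.

The $u_k$ converge to some $u\in\bigcap V_k\subset V_0\cap\mathcal G$. By continuity $f(g_tux')\le c$ for all $t\ge t_*$, while $f(g_{t_k}ux')>c-1/k$ for all $k$. Thus $\bar f(ux')=c$.
\end{proof}

\section{The structure of trapped orbits}\label{trapped}

Throughout this section $x$ is trapped and $Y=\omega(x)$.

\subsection{A set with local product structure}

\begin{proposition}\label{basic}
There are $Y_1\in\mathcal Y(x)$, a compact flow-invariant set $C$ with $Y_1\subset C\subset\{f<c\}$, and $\varepsilon_0\in(0,1/10)$ with the following properties.
\begin{itemize}
\item[(a)] Any two points of $C$ are related by $\leadsto$, through segments that accumulate only on $C$.
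\item[(b)] Let $z\in Z\cap\cN_{\varepsilon_0}$. Suppose that the full orbit of $q$ lies in $\cN_{\varepsilon_0}C$, that its backward limit points lie in $C$, and that its forward limit points lie in $zC$. Then $q\in C$ and $zC=C$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $W=W(x)$ and fix $c'$ with $\sup_Wf<c'<c$. Let $p\leadsto p'$ with $p,p'\in W$. Every accumulation point of the segments lies in $W$, so all but finitely many of them lie in $\{f\le c'\}$. Since $c'$ does not depend on $p,p'$, a diagonal argument shows that
\begin{equation}\label{closed}
\text{if $p_i\leadsto p_i'$ with $p_i,p_i'\in W$, and $p_i\to p$, $p_i'\to p'$, then $p\leadsto p'$.}
\end{equation}

For $Y'\in\mathcal Y(x)$ with $Y\leadsto Y'$, put $\mathcal T(Y')=\{Y''\in\mathcal Y(x):Y'\leadsto Y''\}$. This family contains $Y'$ and its members are subsets of $W$. By \eqref{closed} it is compact for the Hausdorff metric. Also $Y''\in\mathcal T(Y')$ implies $\mathcal T(Y'')\subset\mathcal T(Y')$. By compactness and Zorn's lemma there is $Y_1\in\mathcal T(Y)$ for which $\mathcal T(Y_1)$ is minimal. Thus
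\begin{equation}\label{terminal}
Y''\in\mathcal Y(x)\ \text{ and }\ Y_1\leadsto Y''\quad\Longrightarrow\quad Y''\leadsto Y_1 .
\end{equation}

Define $C=\{p:Y_1\leadsto p\leadsto Y_1\}$. Then $Y_1\subset C\subset W$, the set $C$ is closed by \eqref{closed}, and (a) is clear. A segment from near $Y_1$ to near $Y_1$ can be prolonged at both ends by any fixed time, since $Y_1$ is invariant. Hence $C$ is invariant.

Choose $\varepsilon_0$ so that the closure of $\cN_{\varepsilon_0}C$ lies in $\{f<c\}$, and let $z\in Z\cap\cN_{\varepsilon_0}$. Translating the segments in (a), we see that $zC\leadsto zC$. So if $zC$ meets $C$, then $zC\subset C$. In that case $z^{-1}C$ also meets $C$, and therefore $zC=C$.

In the situation of (b) we have $Y_1\leadsto q\leadsto zY_1$ and $zY_1\in\mathcal Y(x)$. By \eqref{terminal}, $zY_1\leadsto Y_1$. Hence $q\in C$ and $zY_1\subset C\cap zC$, so that $zC=C$.
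\end{proof}

Let $\Sigma=\{z\in Z\cap\cN_{\varepsilon_0}:zC=C\}$, and let $K_0$ be the group generated by $\Sigma$. It contains every $g_t$. Gluing and (b) give the \emph{local product structure}: for $v,z,u$ close enough to $1$,
\begin{equation}\label{lps}
p\in C\ \text{ and }\ vzu\,p\in C\quad\Longrightarrow\quad up\in C\ \text{ and }\ z\in\Sigma .
\end{equation}

\subsection{Loops}
Fix $y=b\Gamma\in Y_1$. An \emph{$\varepsilon$-loop} is an element $\gamma$ of the stabilizer $b\Gamma b^{-1}$ of $y$ of the form
\[
\gamma=e'^{-1}g_Te,\qquad e,e'\in\cN_\varepsilon,\quad T\ge1/\varepsilon,\qquad g_tey\in\cN_\varepsilon C\quad(0\le t\le T).
\]
The orbit of $x$ supplies loops. Indeed, some translate of $\omega(x)$ by $Z$ is as close to $Y_1$ as we like, and $g_t\in Z$. So for every $\varepsilon>0$ there are $z\in Z$, elements $e_0,e_1,\ldots\in\cN_\varepsilon$ and times $T_i\to\infty$ such that
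\begin{equation}\label{returns}
zx=e_0y,\qquad \gamma_i=e_i^{-1}g_{T_i}e_0\ \text{ is an $\varepsilon$-loop for each } i\ge1 .
\end{equation}

\begin{lemma}\label{loop}
For small $\varepsilon$, every $\varepsilon$-loop can be written as
\[
\gamma=v\,zg_T\,u=h\,z'g_T\,h^{-1}
\]
with $v,z,u,z',h\in\cN_{O(\varepsilon)}$, $z\in\Sigma$ and $uy\in C$.
\end{lemma}

\begin{proof}
Factor $e=v_1z_1u_1$, and then $e'^{-1}(g_Tv_1g_{-T})z_1=vzu_2$. This gives the first form, with $u=(g_{-T}u_2g_T)u_1$. For $0\le t\le T$ we have
\[
g_tuy=(g_{t-T}u_2g_{T-t})\,z_1^{-1}\,(g_tv_1^{-1}g_{-t})\,g_tey\in\cN_{O(\varepsilon)}C .
\]
Also $g_Tuy=z^{-1}v^{-1}y$, because $\gamma y=y$. So the whole orbit of $uy$ lies in $\cN_{O(\varepsilon)}C$. It is backward asymptotic to the orbit of $y$ and forward asymptotic to that of $z^{-1}y$. Proposition~\ref{basic}(b) gives $uy\in C$ and $z\in\Sigma$.

Put $a=zg_T$. The map $u_0\mapsto(u_0\gamma)^+=a^{-1}(u_0v)^+a\,u$ sends a closed ball of radius $O(\varepsilon)$ in $U^+$ into itself, so it has a fixed point $u_0$. Then $u_0\gamma u_0^{-1}=v'a'$ with $a'=z'g_T$ and $v',z'\in\cN_{O(\varepsilon)}$. Likewise $v_0\mapsto v'a'v_0a'^{-1}$ has a fixed point $v_0\in\cN_{O(\varepsilon)}$. Take $h=u_0^{-1}v_0$.
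\end{proof}

\begin{lemma}\label{words}
For small $\varepsilon$, every product of $\varepsilon$-loops has the form $vku$ with $v,u\in\cN_{O(\varepsilon)}$, $k\in K_0$, and $uy,\,v^{-1}y\in C$. The implied constant does not depend on the number of factors.
\end{lemma}

\begin{proof}
Since $v^{-1}y=kuy$, the claim on $v^{-1}y$ follows from the others. Let $\rho=O(\varepsilon)$ bound $|v|$ and $|u|$ in Lemma~\ref{loop}. There is a constant $M\ge1$ such that, when $|u|,|v|\le2\rho$, the three factors of $uv$ lie in $\cN_{M\rho}$. For $k\in Z$ let $\theta(k)$ be the least $\theta$ with $|kvk^{-1}|\le\theta|v|$ and $|k^{-1}uk|\le\theta|u|$ for all $u,v$. This function is submultiplicative and at most $2$ on $\Sigma$. For small $\varepsilon$ every loop has $\theta(zg_T)\le1/(8M)$.

We prove the lemma for products of $\ell$ loops by induction, together with the bounds
\[
|v|\le2\rho,\qquad|u|\le(2-2^{1-\ell})\rho,\qquad\theta(k)\le(4M)^{-\ell}.
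\]
The case $\ell=1$ is Lemma~\ref{loop}. Let $\beta=vku$ be a product of $\ell$ loops and $\gamma=v_0k_0u_0$ a further loop. Factor $u_0v=v'zu'$. Both $v^{-1}y$ and $u_0y=v'zu'\cdot v^{-1}y$ lie in $C$. So \eqref{lps} gives $z\in\Sigma$ and $u'v^{-1}y\in C$. Now
\[
\gamma\beta=(v_0\cdot k_0v'k_0^{-1})\,(k_0zk)\,(k^{-1}u'k\cdot u).
\]
The middle factor lies in $K_0$, and the last factor maps $y$ to $k^{-1}u'v^{-1}y\in C$. The first factor has size at most $\rho+2M\rho/(8M)\le2\rho$. The last has size at most $|u|+2M\rho(4M)^{-\ell}\le|u|+2^{-\ell}\rho$. Finally $\theta(k_0zk)\le(4M)^{-\ell-1}$.
\end{proof}

\subsection{The algebraic group of the loops}
The Zariski closure of the semigroup generated by the $\varepsilon$-loops is an algebraic group. It shrinks as $\varepsilon$ decreases, so it is independent of $\varepsilon$ for small $\varepsilon$. Let $\mathbf L$ be its identity component and $\fl\subset\fg$ the Lie algebra of $\mathbf L(\R)$. The group $b^{-1}\mathbf Lb$ is defined over $\Q$. Loops have infinite order by Lemma~\ref{loop}, so $\dim\mathbf L>0$. Each loop preserves a lattice in $\fl$, and hence
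\begin{equation}\label{det}
\det(\Ad\gamma|_{\fl})=\pm1 .
\end{equation}

\begin{proposition}\label{group}
\begin{itemize}
\item[(a)] We have $\fl=\bigoplus_\alpha\fl\cap\fg_\alpha$ and $\sum_\alpha\alpha\dim(\fl\cap\fg_\alpha)=0$. For small $\varepsilon$ and $h$ as in Lemma~\ref{loop}, also $\fl=\bigoplus_\alpha\fl\cap\Ad(h)\fg_\alpha$, with summands of the same dimensions.
\item[(b)] Every connected semisimple Lie subgroup $J\subset Z\cap\mathbf L(\R)$ preserves $C$.
\item[(c)] If $\mathbf L\ne\mathbf G$, then $x$ is exceptional.
\end{itemize}
\end{proposition}

\begin{proof}
(a) The eigenvalues of $\Ad\gamma$ on $\Ad(h)\fg_\alpha$ have modulus $e^{\alpha T+O(\varepsilon)}$. For small $\varepsilon$ these ranges are disjoint, so the invariant subspace $\fl$ is the sum of the spaces $\fl\cap\Ad(h)\fg_\alpha$. For $h$ near $1$, upper semicontinuity gives $\dim(\fl\cap\Ad(h)\fg_\alpha)\le\dim(\fl\cap\fg_\alpha)$. Summing over $\alpha$ forces equality throughout. By \eqref{det}, $T\sum\alpha\dim(\fl\cap\fg_\alpha)=O(\varepsilon)$, so the sum vanishes.

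(b) By Lemma~\ref{words}, the map $\pi$ sends all products of loops into $K_0$. It is regular on a Zariski open set and is the identity on $Z$. Hence $J$ lies in the Zariski closure of $K_0$.

Let $K_1$ be the closure of $K_0$ in the usual topology, $K_1^\circ$ its identity component and $\fk_1$ its Lie algebra. We use the commutator estimate of Zassenhaus: $|[a,a']|\le|a'|/2$ for $a,a'\in\cN_{1/10}$. It shows that, for some $r$, all $r$-fold iterated commutators of elements of $\Sigma$ are so close to $1$ that they lie in $K_1^\circ$. So the $r$-th term of the lower central series of $K_0$ lies in $K_1^\circ$. Taking Zariski closures and using $J=[J,J]$, we find that $J$ lies in the Zariski closure of $K_1^\circ$. A Lie algebra and its algebraic hull have the same derived algebra \cite[Corollary 7.9]{Borel}. Hence $\operatorname{Lie}J\subset[\fk_1,\fk_1]$ and $J\subset K_1$.

(c) Let $\boldsymbol v$ span $\bigwedge^{\dim\fl}\fl$. By \eqref{returns} and \eqref{det}, the vectors $g_{T_i}e_0\boldsymbol v=\pm e_i\boldsymbol v$ are bounded. So $e_0\boldsymbol v$ has no component of positive weight. Thus $zx=e_0b\Gamma$ is exceptional, with $\mathbf H=b^{-1}\mathbf Lb$, and so is $x$.
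\end{proof}

\section{Proof of Theorem~\ref{main}}\label{mainproof}

\subsection{Outline}
We keep the notation of Section~\ref{trapped} and prove the following rigidity statement.

\begin{proposition}\label{rigid}
If $G$ has real rank at least two and $\mathbf L=\mathbf G$, then $C=X$.
\end{proposition}

This implies Theorem~\ref{main}. Indeed, for $c<\sup f$ we cannot have $C=X$. So every trapped point is exceptional, by Proposition~\ref{group}(c). Hence a non-exceptional $x$ with $\bar f(x)<c$ is free, and Proposition~\ref{attain} applies with $\mathcal G=U^+$.

Assume that $\mathbf L=\mathbf G$. The proof has three steps.
\begin{enumerate}
\item[I.] The set $C$ is invariant under $Z$.
\item[II.] The flow on $C$ has positive entropy, and every proper closed invariant subset has smaller entropy.
\item[III.] Measure rigidity forces $C=X$.
\end{enumerate}

\subsection{Proof of Step I}\label{stepone}
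Let $K=\{z\in Z:zC=C\}$, a closed subgroup with Lie algebra $\fk$. Choose connected neighbourhoods $V^\pm$ of $1$ in $U^\pm$ so small that $\{(u,v)\in V^+\times V^-:\pi(uv)\in K\}$ is the zero set of a real analytic map. Let $\Lambda^\pm\subset U^\pm$ be the set of factors $\beta^\pm$, where $\beta$ runs through all products of $\varepsilon$-loops. For small $\varepsilon$ the closure of $\Lambda^\pm$ lies in $V^\pm$. By Lemma~\ref{words}, and by \eqref{lps} applied to $v^{-1}y$ and $uy$,
\begin{equation}\label{holonomy}
\pi(uv)\in K\qquad(u\in\Lambda^+,\ v\in\Lambda^-).
\end{equation}
Since $\mathbf L=\mathbf G$, the set $\Lambda^\pm$ is Zariski dense in $U^\pm$.

We claim that an analytic function $\phi$ on $V^+$ that vanishes on $\Lambda^+$ is zero. Fix a loop $\gamma=hah^{-1}$ with $a=z'g_T$. The set $\Lambda^+$ is mapped into itself by $u\mapsto(u\gamma)^+$. In the birational chart $\xi=\log\,(uh)^+$ this map becomes the linear contraction $P=\Ad(a^{-1})|_{\fu^+}$. We work in this chart, where $0$ lies in the closure of $\Lambda^+$. Choose $0<\theta_0<\theta_1<1$ so that the moduli of all eigenvalues of $P$ lie in $(\theta_0,\theta_1)$.

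Let $\phi_r$ be the Taylor polynomial of $\phi$ at $0$ of degree $r$. For $\xi\in\Lambda^+$ we have $\phi(P^\ell\xi)=0$, and so $\phi_r(P^\ell\xi)=O(\theta_1^{r\ell})$ as $\ell\to\infty$. Split $\phi_r$ into generalized eigenvectors of the operator of composition with $P$. The component with eigenvalue $\zeta$ contributes $\zeta^\ell$ times a polynomial in $\ell$ to $\phi_r(P^\ell\xi)$. Hence each component with $|\zeta|>\theta_1^r$ vanishes on $\Lambda^+$, and is zero by Zariski density. The operator preserves degrees, and its eigenvalues in degree $j$ have modulus at least $\theta_0^j$. Letting $r\to\infty$, we see that the whole Taylor series vanishes. This proves the claim. The same argument applies to $\Lambda^-$, with the map $v\mapsto(\gamma v)^-$.

So \eqref{holonomy} holds on all of $V^+\times V^-$. For $\xi\in\fg_\alpha$ and $\xi'\in\fg_{-\alpha}$ with $\alpha>0$ we have
\[
\pi(\exp s\xi\,\exp s\xi')=\exp\bigl(s^2[\xi,\xi']+O(s^3)\bigr),
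\]
so $[\xi,\xi']\in\fk$. These brackets together with $\fu^\pm$ span an ideal of $\fg$. The complementary ideal is semisimple and lies in $\fg_0$, so it is contained in $\fk$ by Proposition~\ref{group}(b). Therefore $\fk=\fg_0$ and $K=Z$.

\subsection{Proof of Step II}\label{steptwo}
Give $X$ the metric induced by a right invariant Riemannian metric on $G$. Let $\mathsf h$ be the topological entropy of $g_1$ on $C$. Two orbits in $C$ that stay close for all $t\ge0$ differ by a small element of $U^-Z$, and such differences are not expanded. So $g_1|_C$ is entropy expansive. By \cite{Bowen72}, metric entropy on $C$ is upper semicontinuous, and the entropy of a closed invariant subset is computed by every sufficiently fine open cover.

We first show that orbit segments can be concatenated inside $C$. Given $\delta>0$, there is $\tau_0$ with this property: any finite list of orbit segments in $C$, each of length at least $1$, is followed within distance $\delta$ by a single orbit in $C$, with pauses of length at most $\tau_0$ between consecutive segments. To see this, take a fine finite net in $C$, and use Proposition~\ref{basic}(a) to fix a connecting segment near $C$ for each ordered pair of its points. Let $\tau_0$ bound their lengths. For any $q,q'\in C$, two gluings and Proposition~\ref{basic}(b) give
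\[
uq\in C,\qquad g_\tau uq=vzq',
\]
with $\tau\le\tau_0$ and $u,v,z$ small. Apply this repeatedly, with $q$ the end of the orbit built so far and $q'$ the start of the next segment. The displacements caused at earlier times by the elements $u$ are bounded by a geometric series.

Let $S(T,\delta)$ be the largest size of a $(T,\delta)$-separated subset of $C$. We claim that for each $\delta$
\begin{equation}\label{upper}
S(T,\delta)\ll_\delta e^{\mathsf hT}\qquad(T\ge1).
\end{equation}
Concatenate $k$ segments from such a subset with accuracy $\delta/4$, in all possible ways. Record the $k$ starting times up to an error during which the flow moves by less than $\delta/4$. There are at most $M^k$ records, where $M$ depends only on $\delta$. Different lists with the same record give $\delta/4$-separated orbits. Hence $S(k(T+\tau_0),\delta/4)\ge(S(T,\delta)/M)^k$, and \eqref{upper} follows on letting $k\to\infty$.

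The infinitely many points $uy$ with $u\in\Lambda^+$ lie in $C$, and the orbits of any two of them eventually separate by a fixed amount. So $S(T,\delta)$ is unbounded for small $\delta$, and \eqref{upper} gives $\mathsf h>0$.

Now suppose that a closed flow-invariant set $C'\subsetneq C$ has entropy $\mathsf h$, and pick $q\in C\setminus C'$. By entropy expansivity and subadditivity for open covers, there is $\delta<\operatorname{dist}(q,C')$ such that $C'$ contains $(T,\delta)$-separated sets of size at least $e^{\mathsf hT}$ for all integers $T\ge1$. Let $\tau_0$ correspond to accuracy $\delta/4$, and fix an integer $T_0>2\tau_0+1$. For integers $1\le j<r$, concatenate a segment in $C'$ of length $jT_0$, the unit segment starting at $q$, and a segment in $C'$ of length $(r-j)T_0$. As above, each $j$ gives $\gg e^{\mathsf hrT_0}$ orbits that are $\delta/4$-separated. Orbits belonging to $j<j'$ are separated too, since the first is near $q$ at a time when the second is still near $C'$. Thus
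\[
S((r+1)T_0,\delta/4)\gg(r-1)\,e^{\mathsf hrT_0},
\]
which contradicts \eqref{upper} for large $r$.

\subsection{Proof of Step III}
Let $A$ be the group of real points of a maximal $\R$-split torus containing $(g_t)$. Its identity component $A^\circ$ has finite index in $A$ and lies in $Z$. We use the following case of a theorem of Einsiedler and Lindenstrauss.

\begin{theorem}[{\cite[Theorem 1.1]{EL}}]\label{ELthm}
Let $\mathbf G$ and $X$ be as in Section~\ref{flows}, with real rank at least two. Let $\mu$ be an $A$-invariant and ergodic probability measure on $X$ for which some element of $A$ has positive entropy. Then either $\mu$ is the Haar measure, or $\mu$ is supported on a closed orbit of a closed subgroup $H\subset G$ that is not Zariski dense.
\end{theorem}

In \cite{EL} the algebraic support of $\mu$ is split into a torus factor, a Haar factor, a zero entropy factor and rank one factors. If the support is the $\Q$-almost simple group $\mathbf G$ itself, our hypotheses leave only the Haar factor.

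The $g_1$-invariant probability measures on $C$ with entropy $\mathsf h$ form a nonempty compact convex set. By Step I the abelian group $A^\circ$ acts on this set, and so has fixed points in it. Let $\mu_0$ be an extreme point of the set of fixed points. It is $A^\circ$-ergodic, because entropy is affine and $\mathsf h$ is maximal. By Step II the support of $\mu_0$ is $C$. Let $\mu$ be the average of $\mu_0$ over $A/A^\circ$. It is $A$-ergodic and has entropy $\mathsf h>0$ for $g_1$.

Suppose that the second alternative of Theorem~\ref{ELthm} holds. Then $C\subset Hy$. As this orbit is closed, every $g$ near $1$ with $gy\in C$ lies in $H$. So $H$ contains all $g_t$ and, for small $\varepsilon$, the factors $v,z,u$ of every $\varepsilon$-loop. This contradicts $\mathbf L=\mathbf G$.

Hence $\mu$ is the Haar measure. Then the closed invariant set $C$ has positive Haar measure, and $C=X$ by ergodicity of the flow. This proves Proposition~\ref{rigid} and Theorem~\ref{main}. \qed

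\section{Proofs of Theorems~\ref{interval} and \ref{coprime}}\label{matrixproof}

\subsection{Dynamical reformulation}
From now on $G=\SL_d(\R)$ with $d\ge3$ and $\Gamma=\SL_d(\Z)$, and $X$ is the space of unimodular lattices. Put
\[
g_t=\begin{pmatrix}e^{t/m}I_m&0\\0&e^{-t/n}I_n\end{pmatrix},\qquad
u_\Omega=\begin{pmatrix}I_m&\Omega\\0&I_n\end{pmatrix},\qquad x_\Omega=u_\Omega\Z^d .
\]
Then $U^+=\{u_\Omega\}$ and $\kappa=1/m+1/n$. Define
\[
f(x)=\Bigl(\min_{(\boldsymbol a,\boldsymbol b)\in x\setminus\{0\}}\max\{\|\boldsymbol a\|_2,\|\boldsymbol b\|_1\}\Bigr)^{-d/m}.
\]
This is a height function by Mahler's criterion. Dani's correspondence \cite{Dani}, in the form \cite[Proposition 1.2]{K}, says that
\[
\bar f(x_\Omega)=1/\TT(\Omega).
\]
To attain the Lagrange constant $\lambda>0$ we therefore take $c=1/\lambda$.

The group $U^-Z$ preserves $E_0=\{0\}\times\R^n$, and $E_\Omega=u_\Omega^{-1}E_0$. So $x_{\Omega'}\in U^-Zx_\Omega$ implies $E_{\Omega'}\in\Gamma E_\Omega$. In that case the entries of $\Omega$ and of $\Omega'$ generate the same field, and one matrix is of number field type exactly when the other is. Both $\mathcal I$ and the set of matrices not of number field type are $G_\delta$ sets. So either can serve as $\mathcal G$ in Proposition~\ref{attain}, with $x=x_\Omega$ for an $\Omega$ in the set and $x'=\Z^d$.

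Moreover, $\TT=0$ almost everywhere. Also $\mathcal I$ contains badly approximable matrices, because its complement has dimension $mn-1$. Theorems~\ref{interval} and \ref{coprime} thus follow from the next statement.

\begin{proposition}\label{algebraic}
Suppose that some point of $U^-Zx_\Omega$ is trapped. Then $\Omega\notin\mathcal I$. If $\gcd(m,n)=1$, then $\Omega$ is of number field type.
\end{proposition}

We apply Section~\ref{trapped} to a trapped point $x=wx_\Omega$ with $w\in U^-Z$. The word ``rational'' now refers to the rational structure on $\R^d$ given by the lattice $y$. For this structure $\mathbf L$ is defined over $\Q$.

\begin{lemma}\label{unbounded}
Let $V=V_1\oplus V_2$ be a rational subspace with $V_1\ne0$. No connected semisimple subgroup $J\subset Z\cap\mathbf L(\R)$ acts trivially on $V_2$ and transitively on $V_1\setminus\{0\}$.
\end{lemma}

\begin{proof}
By Minkowski's theorem, $y\cap V$ contains nonzero vectors with arbitrarily small $V_2$-component. Such a group $J$ could make the $V_1$-component small as well. Then $Jy$ would be unbounded, contrary to Proposition~\ref{group}(b).
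\end{proof}

\subsection{Algebraic dependence}
One of the subgroups $\SL_m(\R)$, $\SL_n(\R)$ of $Z$ has size at least $2$. So Lemma~\ref{unbounded} shows that $\mathbf L\ne\mathbf G$. Put $\fl^\pm=\fl\cap\fu^\pm$. By Proposition~\ref{group}(a) these two spaces have the same dimension. As $\fu^+$ and $\fu^-$ generate $\fg$, it follows that
\[
\dim\fl^+<mn .
\]

Take $z$, $e_0$ and $\gamma_i$ from \eqref{returns}, for a small $\varepsilon$. The linear map $\varphi=e_0^{-1}zwu_\Omega$ takes $\Z^d$ to $y$, and $E_\Omega$ to $e_0^{-1}E_0$. Write $\gamma_i=h_iz_i'g_{T_i}h_i^{-1}$ as in Lemma~\ref{loop}. Then $E^{(i)}=h_iE_0$ is the sum of the generalized eigenspaces of $\gamma_i$ for eigenvalues of modulus less than $1$. For unit vectors $\boldsymbol\xi\in E^{(i)}$, the vectors $g_{T_i}e_0\boldsymbol\xi=e_i\gamma_i\boldsymbol\xi$ are bounded. So the first $m$ coordinates of $e_0\boldsymbol\xi$ are $O(e^{-T_i/m})$. Hence
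\[
E^{(i)}\to e_0^{-1}E_0=\varphi E_\Omega .
\]

Fix a maximal torus of $\mathbf L$ defined over $\overline\Q$. A power of $\gamma_i$ lies in $\mathbf L$, and its semisimple part is conjugate into this torus under $\mathbf L(\CC)$. So the complexification of $E^{(i)}$ lies in the $\mathbf L(\CC)$-orbit of a sum of weight spaces of the torus. There are finitely many such orbits in the Grassmannian, and each is defined over $\overline\Q$. One of them contains infinitely many $E^{(i)}$. The stabilizer of $E^{(i)}$ in $\fl$ is $\fl\cap\Ad(h_i)(\fg_0\oplus\fu^-)$, so by Proposition~\ref{group}(a) this orbit has dimension $\dim\fl^+$. Its Zariski closure contains $\varphi E_\Omega$. Therefore the field generated by the entries of $\Omega$ has transcendence degree at most $\dim\fl^+<mn$, and $\Omega\notin\mathcal I$.

We note one further consequence. If $\fl^+=0$, the orbit is a single point. Then $E_\Omega$ is invariant under $\varphi^{-1}\gamma_i\varphi\in\SL_d(\Z)$ for some $i$.

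\subsection{The coprime case}\label{coprimeproof}
Now let $\gcd(m,n)=1$. For small $\varepsilon$, every positive power of an $\varepsilon$-loop has irreducible characteristic polynomial. Indeed, a monic integer factor has constant term $\pm1$. If it has $m'$ large roots and $n'$ small ones, this gives $T(m'/m-n'/n)=O(\varepsilon)$. So $m'/m=n'/n$, and $(m',n')$ is $(0,0)$ or $(m,n)$.

It therefore suffices to prove that $\fl^+=0$. Suppose not. We will construct a group forbidden by Lemma~\ref{unbounded}, using the following classification.

\begin{lemma}[\cite{Serre}, see also {\cite[Table 4.2]{Pink}}]\label{classification}
Let a complex simple Lie algebra act irreducibly on a space $S$, and suppose that some semisimple element of it has exactly two eigenvalues on $S$. Then one of the following holds.
\begin{itemize}
\item[(i)] The image of the algebra is $\mathfrak{sl}(S)$.
\item[(ii)] The algebra is $\mathfrak{sl}_l$ acting on $\bigwedge^j\CC^l$ with $2\le j\le l-2$, and the two multiplicities are $\binom{l-1}{j-1}$ and $\binom{l-1}{j}$.
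\item[(iii)] The space $S$ is a standard symplectic, standard orthogonal, spin or half-spin module of dimension at least $4$, and the two multiplicities are equal.
\end{itemize}
\end{lemma}

In cases (ii) and (iii) the pair of multiplicities does not depend on the element, and the two numbers have a common prime factor. In case (ii) this is because they are in the ratio $j:(l-j)$ and have sum $\binom lj>l$.

The group $\mathbf L$ contains a power of a loop, so it is irreducible over $\Q$, and hence reductive. Let $\Pi$ be the projection of $\R^d$ onto $\R^m\times\{0\}$ along $E_0$. It has rank $m$ and corank $n$. By Proposition~\ref{group}(a), $\operatorname{ad}\Pi$ is a derivation of $\fl$. It preserves the centre of $\fl$, which contains no nonzero nilpotent element, so $\fl^+\subset[\fl,\fl]$. Choose a $\Q$-simple ideal $\fh$ of $[\fl,\fl]$ on which $\operatorname{ad}\Pi$ is nonzero. Derivations of $\fh$ are inner, so
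\[
\Pi=\mu+\nu,\qquad 0\ne\mu\in\fh,\qquad[\nu,\fh]=0,
\]
with $\mu$ and $\nu$ semisimple. Write $\fh_\CC=\bigoplus_\sigma\fh_\sigma$ as a sum of simple ideals, and correspondingly $\mu=\sum\mu_\sigma$. The Galois group of $\overline\Q/\Q$ permutes the $\fh_\sigma$ transitively. The $\fh$-isotypic components of $\CC^d$ are $\mathbf L$-invariant, so by irreducibility it permutes them transitively too.

Each component has the form $\bigl(\bigotimes_\sigma S_\sigma\bigr)\otimes\CC^r$, where $S_\sigma$ is an irreducible $\fh_\sigma$-module and $r$ is the same for all components. Here $\mu_\sigma$ acts on $S_\sigma$ and $\nu$ acts on $\CC^r$. Since $\Pi$ has only two eigenvalues, at most one of these operators is non-scalar on a given component. Consequently, for every tensor factor $S$ of a component:
\begin{itemize}
\item[($\dagger$)] If the operator on $S$ is scalar, the rank and corank of $\Pi$ on the component are multiples of $\dim S$. Otherwise the operator has two eigenvalues, and the rank and corank are their multiplicities times the dimension of the product of the other factors.
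\end{itemize}
We combine ($\dagger$) with $\gcd(m,n)=1$ four times.

First, let $S$ be a nontrivial module $S_\sigma$ occurring in some component. Then every component has a factor that is Galois conjugate to $S$. Some conjugate belongs to an ideal with $\mu_{\sigma'}\ne0$, so Lemma~\ref{classification} applies to it. In cases (ii) and (iii), the common prime factor would divide $m$ and $n$. Hence all $\fh_\sigma$ are isomorphic to one $\mathfrak{sl}_k$, and every nontrivial $S_\sigma$ is the standard module or its dual.

Second, each component has exactly one nontrivial $S_\sigma$. Otherwise all components have at least two. On one of these the operator is scalar, so $k$ divides $m$ and $n$.

Third, suppose that $k\ge3$ and that both the standard module and its dual occur for some $\sigma$, and hence for every $\sigma$. If $\mu_\sigma\ne0$, the ranks of $\Pi$ on these two components are $ra$ and $r(k-a)$ for some $a$. If $\mu_\sigma=0$, they are multiples of $k$. Again $k$ divides $m$ and $n$. So exactly one component belongs to each $\sigma$.

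Fourth, the associative $\Q$-algebra generated by the rational points of $\fh$ now has complexification $\prod_\sigma M_k(\CC)$. So it is a central simple algebra of degree $k$ over a number field $F$. Its Schur index divides both $k$ and $r$, and so by ($\dagger$) it divides $m$ and $n$. Hence the algebra is $M_k(F)$, and the rational points of $\fh$ form $\mathfrak{sl}_k(F)$.

It follows that there is a rational subspace $V\cong F^k\otimes_\Q\R=\bigoplus_{\wp}F_\wp^k$, where $\wp$ runs over the infinite places of $F$, on which $\fh=\bigoplus_\wp\mathfrak{sl}_k(F_\wp)$ acts in the standard way. Each component $\mu_\wp$ of $\mu$ is semisimple of trace zero. If it is nonzero, it has two eigenvalues differing by $1$, so it is diagonalizable over $F_\wp$.

Suppose that all eigenspaces of all $\mu_\wp$ were lines. Then $k=2$, and $\Pi$ would have half the full rank on every component. This gives $m=n$, which is impossible for coprime $m,n$ with $d\ge3$. So some $\mu_\wp$ has an eigenspace $V_1\subset F_\wp^k$ of dimension at least $2$ over $F_\wp$. Let $V_2$ be the sum of its other eigenspace, if any, and of the summands at the other places. Let $J\subset\SL_k(F_\wp)$ be the special linear group of $V_1$, acting trivially on the other eigenspace. It is connected and semisimple, lies in $\mathbf L(\R)$, and commutes with $\mu$ and $\nu$. Hence it lies in $Z$. This contradicts Lemma~\ref{unbounded}, and Proposition~\ref{algebraic} is proved. \qed

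\section{Proof of Theorem~\ref{dimension}}\label{dimproof}

Let $\mathcal P=\mathcal I$ or, if $\gcd(m,n)=1$, let $\mathcal P$ alternatively be the set of matrices not of number field type. Put $c=1/\lambda$ and $\mathcal F=\{\Omega\in\mathcal P:\TT(\Omega)>\lambda\}$. It is enough to prove that
\begin{equation}\label{goal}
\dim_H\mathcal F\le\dim_H\{\Omega\in\mathcal P:\TT(\Omega)=\lambda\}.
\end{equation}
The unrestricted statements follow because the complement of $\mathcal P$ has dimension $mn-1$ in the first case and is countable in the second.

For $\Omega\in\mathcal F$ the point $x_\Omega$ is free, by Proposition~\ref{algebraic}. Run the construction of Proposition~\ref{attain} with $x'=\Z^d$ and $u_0=u_\Omega$. It gives matrices $\Omega_0=\Omega,\Omega_1,\Omega_2,\ldots$ converging to some $\Omega^*\in\mathcal P$ with $\TT(\Omega^*)=\lambda$. Fix one such run for each $\Omega\in\mathcal F$. Implied constants below depend only on $m,n,\lambda$ and the norms.

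We claim that, for large $t$ and any ball $B$ of radius $e^{-\kappa t}$, the set $\{\Omega\in\mathcal F:\Omega^*\in B\}$ is covered by $\exp(O(\log^2t))$ balls of the same radius. This number is $e^{o(t)}$, so the claim implies \eqref{goal}.

Whenever $f(g_\tau x_\Xi)\le c$, choose $\beta_\Xi(\tau)\in\Gamma$ with $\|g_\tau u_\Xi\beta_\Xi(\tau)\|=O(1)$. Since $g_\tau u_\Xi=u_{e^{\kappa\tau}(\Xi-\Xi')}g_\tau u_{\Xi'}$, we have:
\begin{itemize}
\item[(i)] as $\Xi$ ranges over a ball of radius $O(e^{-\kappa\tau})$, the matrix $\beta_\Xi(\tau)$ takes $O(1)$ values;
\item[(ii)] the matrix $\beta_\Xi(\tau)$ determines $\Xi$ up to $O(e^{-\kappa\tau})$.
\end{itemize}

Consider a step from $\Omega_{i-1}$ to $\Omega_i$ with $s=s_i\le t$, and suppose that $\Omega_i$ lies in a given ball of radius $e^{-\kappa t}$. By Lemma~\ref{detour}, $\|\Omega_i-\Omega_{i-1}\|\le e^{-\kappa s}$, and $g_su_{\Omega_i}\gamma=wg_su_{\Omega_{i-1}}$ for some $\gamma\in\Gamma$ and $w\in U^-Z$. By \eqref{sparse} we have $\|w\|\le t$ and $s>t_*$. Conjugation by $g_{\tau-s}$ with $\tau\ge s$ does not increase $\|w\|$. Therefore
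\[
\|\beta_{\Omega_i}(\tau)^{-1}\,\gamma\,\beta_{\Omega_{i-1}}(\tau)\|=O(t)\qquad(\tau\ge s).
\]
There are at most $t$ choices for the integer $s$. Given $s$, by (i) there are $O(1)$ choices for $\beta_{\Omega_i}(s)$, $\beta_{\Omega_{i-1}}(s)$ and $\beta_{\Omega_i}(t)$. The estimate at $\tau=s$ then leaves $O(t^{d^2})$ choices for $\gamma$. The estimate at $\tau=t$ leaves $O(t^{d^2})$ choices for $\beta_{\Omega_{i-1}}(t)$. By (ii), $\Omega_{i-1}$ lies in one of $O(t^{2d^2+1})$ balls of radius $e^{-\kappa t}$.

Finally let $\Omega^*\in B$, and let $k$ be the number of indices $i\ge1$ with $s_i\le t$. Then $k\le\log t$ by \eqref{sparse}, and
\[
\|\Omega^*-\Omega_k\|\le\sum_{i>k}e^{-\kappa s_i}=O(e^{-\kappa t}).
\]
So $\Omega_k$ lies in one of $O(1)$ balls of radius $e^{-\kappa t}$. Undoing the $k$ steps one at a time, and summing over the possible values of $k$, proves the claim. \qed

\begin{thebibliography}{99}

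\bibitem{AW} A.~Agin and B.~Weiss. The Dirichlet spectrum. arXiv:2412.05858.

\bibitem{Benoist} Y.~Benoist. Propri\'et\'es asymptotiques des groupes lin\'eaires II. \emph{Adv. Stud. Pure Math.}, 26:33--48, 2000.

\bibitem{Borel} A.~Borel. \emph{Linear algebraic groups}. Second edition, Springer, 1991.

\bibitem{Bowen72} R.~Bowen. Entropy-expansive maps. \emph{Trans. Amer. Math. Soc.}, 164:323--331, 1972.

\bibitem{Bowen74} R.~Bowen. Some systems with unique equilibrium states. \emph{Math. Systems Theory}, 8:193--202, 1974.

\bibitem{Brin} M.~I. Brin. Topological transitivity of one class of dynamic systems and flows of frames on manifolds of negative curvature. \emph{Funct. Anal. Appl.}, 9:8--16, 1975.

\bibitem{CWZ} Y.~Cheung, Z.~W. Wang and R.~Zhang. Existence of a Hall ray in two-dimensional Lagrange spectra. arXiv:2609.23464.

\bibitem{CF} T.~W. Cusick and M.~E. Flahive. \emph{The Markoff and Lagrange spectra}. Amer. Math. Soc., 1989.

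\bibitem{Dani} S.~G. Dani. Divergent trajectories of flows on homogeneous spaces and Diophantine approximation. \emph{J. Reine Angew. Math.}, 359:55--89, 1985.

\bibitem{EL} M.~Einsiedler and E.~Lindenstrauss. On measures invariant under tori on quotients of semisimple groups. \emph{Ann. of Math. (2)}, 181:993--1031, 2015.

\bibitem{Hall} M.~Hall, Jr. On the sum and product of continued fractions. \emph{Ann. of Math. (2)}, 48:966--993, 1947.

\bibitem{HSW} M.~Hussain, J.~Schleischitz and B.~Ward. On the Folklore set and Dirichlet spectrum for matrices. arXiv preprint, 2024.

\bibitem{K} D.~Kleinbock. Density of the multidimensional Lagrange spectrum. arXiv:2608.30735.

\bibitem{KM} D.~Y. Kleinbock and G.~A. Margulis. Bounded orbits of nonquasiunipotent flows on homogeneous spaces. \emph{Amer. Math. Soc. Transl. Ser. 2}, 171:141--172, 1996.

\bibitem{Moreira} C.~G. Moreira. Geometric properties of the Markov and Lagrange spectra. \emph{Ann. of Math. (2)}, 188:145--170, 2018.

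\bibitem{Pink} R.~Pink. $\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture. \emph{J. Reine Angew. Math.}, 495:187--237, 1998.

\bibitem{Schmidt} W.~M. Schmidt. Badly approximable systems of linear forms. \emph{J. Number Theory}, 1:139--154, 1969.

\bibitem{Serre} J.-P. Serre. Groupes alg\'ebriques associ\'es aux modules de Hodge--Tate. \emph{Ast\'erisque}, 65:155--188, 1979.

\bibitem{Simmons} D.~Simmons. A Hausdorff measure version of the Jarn\'ik--Schmidt theorem. \emph{Math. Proc. Cambridge Philos. Soc.}, 164:413--459, 2018.

\bibitem{WY} Y.~Wei and B.~Yang. Hall's ray and level sets in weighted Lagrange spectra. arXiv:2612.44598.

\bibitem{Winter} D.~Winter. Mixing of frame flow for rank one locally symmetric spaces and measure classification. \emph{Israel J. Math.}, 210:467--507, 2015.

\end{thebibliography}

\end{document}
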